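\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ade}{{\mathbb A}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\St}{{\mathcal S}}
\newcommand{\Sym}{{\mathfrak S}}
\newcommand{\ab}{|\cdot|}
\newcommand{\liea}[1]{\mathfrak{#1}}
\newcommand{\lieg}[1]{\mathrm{#1}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{re}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Dedekind's conjecture for quintic fields]{A nice parabolic subalgebra of $\lieg{E}_8$ and Dedekind's conjecture for quintic fields}
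\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
This paper proves that $\zeta_K/\zeta_F$ is entire for every extension $K/F$ of number fields of degree five. It also proves Artin's holomorphy conjecture for the irreducible four dimensional representations of the symmetric and alternating groups on five letters and for all their twists by Hecke characters. The $L$-functions are realized as Fourier coefficients of a degenerate Eisenstein series on $\lieg{E}_8$. The main step is the evaluation of the unramified generalized Jacquet integral for the nice parabolic subalgebra with Levi factor of type $\lieg{A}_4\times\lieg{A}_3$.

\section*{Introduction}

If $\liea{p}$ is a parabolic subalgebra of a complex semi-simple Lie algebra then its nilradical is graded by the positive integers, and $\liea{p}$ is called \emph{nice} if the first graded piece contains a Richardson element. Baur and Wallach \cite{BW} classified these subalgebras (see also \cite{EK}) with a view to generalized Jacquet integrals for degenerate principal series. For a large class of them, including those given by an even $\liea{sl}_2$-triple, Wallach \cite{Wa} proved holomorphic continuation and multiplicity one over $\RR$. The Jacquet integrals are then the local factors of a Fourier coefficient of an Eisenstein series, and one wants to know which Euler product they form. Here we answer this question for the entry $(0,0,0,0,1,0,0,0)$ in the $\lieg{E}_8$ table of \cite{BW}. Up to abelian $L$-functions, the answer is $\zeta_K/\zeta_F$ for an arbitrary quintic extension $K/F$, and it follows that this quotient is entire. Section 1 contains the statements. Sections 2, 3 and 4 are local, and section 5 is global.

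Dedekind's conjecture asserts that $\zeta_K/\zeta_F$ is entire for every extension of number fields. It is a special case of Artin's conjecture. Aramata and Brauer proved it for normal extensions, and Uchida \cite{U} and van der Waall \cite{vdW} proved it when the normal closure is solvable. Thus five is the first degree in which it was open. Some non-solvable quintic fields can be reached through the modularity of odd icosahedral representations \cite{KW,PS}; see Calegari \cite{Cal} for Galois group $\Sym_5$. That approach requires complex conjugation to be a product of two transpositions. To our knowledge the conjecture was open even over $\QQ$ for the non-solvable quintic fields with three or five real places.

The strategy is due to Jiang and Rallis \cite{JR}. Siegel's work treats degree two, and they obtained $\zeta_K/\zeta_F$ for cubic $K$ from an Eisenstein series on $\lieg{G}_2$. They expressed the hope that the approach would extend to degree five. The orbits that are needed for this were found by Wright and Yukie \cite{WY}. What was missing is the unramified calculation, an integral over a unipotent group of dimension $104$.

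We do not calculate this integral directly. It is a polynomial in $q^{-s}$. Lusztig's results on finite reductive groups give its degree and its leading coefficient, and an intertwining operator restricts its zeros. These data lead to an inequality that turns out to be an equality, which determines the polynomial up to a product of cyclotomic factors of total degree four. One exponential sum, some congruences and a sign then identify that product. The use of intertwining operators to evaluate Whittaker integrals goes back to Casselman and Shalika \cite{CS}. The form of the answer was suggested to us by \cite{JR}, together with the duality of \cite{BZSV} and the description of the special piece of $\lieg{E}_8(a_7)$ in \cite{FJLS}. These last two papers play no part in the proofs.

We must also show that the Eisenstein series has no poles in a certain strip. The poles of the spherical series have been studied by computer in \cite{HS}, and the cancellation of zeta factors along $\liea{sl}_2$-strings is a familiar device (cf.\ \cite{KO}). We need all characters and all sections, so we give a complete argument.

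\section{Statement of the results}

\subsection{Results on $L$-functions}
Let $F$ be a number field. If $\chi$ is a Hecke character then $\Lambda(z,\chi)$ denotes its $L$-function, including the archimedean factors.

\begin{thm}\label{th:main}
Let $K/F$ be an extension of number fields of degree five and let $\chi$ be a unitary Hecke character of $F$. Then
\[
\Lambda(z,\chi\circ N_{K/F})/\Lambda(z,\chi)
\]
is holomorphic for $0<\Re z<1$. It is entire unless $K/F$ is cyclic and $\chi\ab^{it}$ is a nontrivial character of $\mathrm{Gal}(K/F)$ for some real $t$. In particular $\zeta_K/\zeta_F$ is entire.
\end{thm}

Let $\tau$ be the four dimensional standard representation of $\Sym_5$. The Galois group of $F$ permutes the five embeddings of $K$, and so $\tau$ gives an Artin representation $\tau_K$. The quotient in the theorem is $\Lambda(z,\tau_K\otimes\chi)$.

\begin{cor}\label{cor:artin}
Let $\sigma$ be an irreducible four dimensional Artin representation of a number field with image isomorphic to $\Sym_5$ or to $\mathfrak{A}_5$. Then $\Lambda(z,\sigma\otimes\chi)$ is entire for every Hecke character $\chi$.
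\end{cor}

There are no conditions on the base field, the signature or the ramification. We do not prove that $\sigma$ is automorphic.

\subsection{Results on $\lieg{E}_8$}
Let $G$ be the Chevalley group of type $\lieg{E}_8$ over $\ZZ$, with Borel subgroup $B=TU$, roots $\Phi\supset\Phi^+$ and Weyl group $W$. The simple roots $\alpha_i$ and the fundamental weights $\omega_i$ are numbered as in Bourbaki. We normalize $(\alpha,\alpha)=2$ and identify both the characters and the cocharacters of $T$ with the root lattice. Let $w\in G(\ZZ)$ represent the longest element $w_0=-1$.

Put $\omega=\omega_5$ and $\Phi_j=\{\alpha\mid(\alpha,\omega)=j\}$, and let $\liea{g}=\sum\liea{g}_j$ be the corresponding grading. Let $P=MN$ be the parabolic subgroup with Lie algebra $\sum_{j\ge0}\liea{g}_j$, and let $\overline P=M\overline N$ be the opposite one. We write $\Phi_M=\Phi_0$ and $\Phi_N=\bigcup_{j>0}\Phi_j$. We also write $\Delta_M$, $W_M$ and $\rho_M$ for the simple roots, the Weyl group and the half sum of the positive roots of $M$. The weight $\omega$ extends to a character of $P$, and
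\[
(\omega,\omega)=20,\qquad \textstyle\sum_{\alpha\in\Phi_N}\alpha=11\omega,\qquad |\Phi_M^+|=16,\qquad |\Phi_N|=104.
\]

The derived group of $M$ is $\lieg{SL}_4\times\lieg{SL}_5$. The table gives the modules $\liea{g}_j$, up to duality in each factor, and the dimensions $m$ of their irreducible constituents under a principal $\liea{sl}_2$ of $M$.
\[
\begin{array}{cll}
j & \liea{g}_j & m\\[3pt]
1 & \CC^4\otimes\wedge^2\CC^5\quad & 10,8,6,6,4,4,2\\
2 & \wedge^2\CC^4\otimes\CC^5 & 9,7,5,5,3,1\\
3 & \CC^4\otimes\CC^5 & 8,6,4,2\\
4 & \wedge^2\CC^5 & 7,3\\
5 & \CC^4 & 4
\end{array}
\]
We call these constituents \emph{strings}, and let $\St$ be the family of the twenty pairs $(j,m)$. The \emph{level} of a root $\alpha$ is $(\rho_M,\alpha)$. The levels in a string run from $-(m-1)/2$ to $(m-1)/2$, and they lie in $j/2+\ZZ$. From the table,
\begin{equation}\label{eq:num}
\sum_{\St}j=44,\qquad\sum_{\St}\frac{m+1}{2}=62,\qquad m\geq j-1,
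\end{equation}
and $m=j-1$ occurs exactly once for each of $j=2,3,4,5$ and for no other string.

Let $V$ be the dual of $\liea{g}_1$. An element $f\in V$ is a homomorphism from $N$ to the additive group. It is also a linear family $A_t$, $t\in\CC^4$, of alternating forms in five variables: $f(t\otimes x\wedge y)=A_t(x,y)$. We call $f$ \emph{generic} if it lies in the open $M$-orbit. In that case
\[
Z(f)=\{[t]\in\PP^3\mid\operatorname{rank}A_t\le2\}
\]
consists of five points (Theorem \ref{th:WY}).

If $\chi$ is a unitary character of a local field, or of the id\`ele class group, then $I(s,\chi)$ denotes the space of smooth functions on the local or adelic points of $G$ that are finite under the standard maximal compact subgroup and satisfy
\[
\varphi(pg)=\chi(\omega(p))\,|\omega(p)|^{s+11/2}\varphi(g)\qquad(p\in P).
\]
A section $\varphi_s$ is \emph{standard} if its restriction to the maximal compact subgroup is independent of $s$.

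\begin{thm}\label{th:local}
There is a number $p_0$ with the following property. Let $k$ be a finite extension of $\QQ_p$, $p>p_0$, with integers $\OO$ and residue field $\FF_q$. Let $\psi$ be a character of $k$ with conductor $\OO$. Suppose that $f\in V(\OO)$ has generic reduction $\bar f$, and let $c\in\Sym_5$ be the Frobenius permutation of $Z(\bar f)$. Let $\varphi^0_s\in I(s,1)$ be equal to $1$ on $G(\OO)$, and give $N(\OO)$ volume one. Then for $\Re s>11/2$
\[
\int_{N(k)}\varphi^0_s(wu)\,\psi(-f(u))\,du=
\frac{\prod_{(j,m)\in\St}\bigl(1-q^{-js-(m+1)/2}\bigr)}{\det\bigl(1-q^{-s-1/2}\,\tau(c)\bigr)}.
\]
\end{thm}

For a global standard section let $E(g,\varphi_s)=\sum_{\gamma\in P(F)\backslash G(F)}\varphi_s(\gamma g)$. The series converges for $\Re s>11/2$ and has a meromorphic continuation.

\begin{thm}\label{th:eis}
For every number field $F$, every unitary Hecke character $\chi$ and every standard section of $I(s,\chi)$, the series $E(g,\varphi_s)$ is holomorphic for $0\le\Re s<1/2$.
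\end{thm}

\section{Properties of generic characters}

\subsection{Orbits}
The group $M$ acts faithfully on $V$, with the same image as $\lieg{GL}_4\times\lieg{GL}_5$. We will use the following result (\cite{WY}, cf.\ \cite{Bh}).

\begin{thm}\label{th:WY}
Let $F$ be a field of characteristic zero. If $f\in V(F)$ is generic then $A_t$ has rank $4$ except at five points of $\PP^3(\overline F)$, where it has rank $2$. The stabilizer of $f$ in $M(\overline F)$ maps isomorphically onto the group of permutations of these points. Every Galois set with five elements is isomorphic to $Z(f)$ for some generic $f\in V(F)$.
\end{thm}

Fix a generic $f_0\in V(\QQ)$ whose five points are rational. Its stabilizer is a subgroup $\Sym_5$ of $M(\QQ)$. We take $p_0\geq5$ so large that, once the primes up to $p_0$ are inverted, $m\mapsto mf_0$ is an $\Sym_5$-torsor over the open set of generic elements, and the assertion about ranks holds over every residue field. We will enlarge $p_0$ twice more.

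The invariant form identifies $V$ with $\liea{g}_{-1}$. The weighted Dynkin diagram of the nilpotent orbit $\lieg{E}_8(a_7)$ is $2\omega$. Thus the generic elements lie in this orbit, which has dimension $208$. They are Richardson elements for $\overline P$, and $\overline P$ is also their Jacobson--Morozov parabolic subgroup (cf.\ \cite{Car}).

\begin{lm}\label{lm:cell}
Let $k$ be a field of characteristic $0$ or $p>p_0$. Let $f\in V(k)$ be generic and let $\gamma\in G(k)$ lie outside $PwN$. Then there is a homomorphism $x:\mathbb{G}_a\to N\cap\gamma^{-1}P\gamma$ over $k$ with $f(x(t))=t$.
\end{lm}

\begin{proof}
Write $\gamma\in P(k)yb$ with $b\in P(k)$ and $y$ representing an element of $W$. Replacing $f$ by its translate under $b$, we may assume that $\gamma=y$. A root subgroup will do unless $f$ vanishes on all root spaces $\liea{g}_\alpha$ with $\alpha\in\Phi_1$ and $(y\alpha,\omega)\ge0$. In that case $f$, as an element of $\liea{g}_{-1}$, lies in the nilradical of $y^{-1}Py$.

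Suppose that the characteristic is $0$, and write $y^{-1}Py=g\overline Pg^{-1}$. By Richardson's theorem the conjugates of $f$ in the nilradical of $\overline P$ form one $\overline P$-orbit. So $g\in Z_G(f)\overline P$. The centralizer $Z_G(f)$ is contained in the Jacobson--Morozov parabolic subgroup $\overline P$. Hence $y^{-1}Py=\overline P$ and $y\in Pw$, a contradiction.

We have shown that finitely many coordinate subspaces of $V$ contain no generic element in characteristic $0$. This remains true in characteristic $p$ if $p_0$ is large.
\end{proof}

\subsection{The case of a finite field}
Let $q$ be a power of $p>p_0$ and let $\psi_0$ be a nontrivial character of $\FF_q$. For generic $f\in V(\FF_q)$ put $\theta_f=\psi_0\circ f$. By Lemma \ref{lm:cell} there is exactly one function $\varphi_f$ on $P(\FF_q)\backslash G(\FF_q)$ with
\[
\varphi_f(gu)=\theta_f(u)\varphi_f(g)\quad(u\in N(\FF_q)),\qquad\varphi_f(w)=1.
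\]
It is supported on the open cell.

We recall some results on unipotent characters. Let $E$ be an irreducible representation of $W$ and put $E^*=E\otimes\sgn$. Let $\pi_E$ be the corresponding constituent of $\Ind_{B(\FF_q)}^{G(\FF_q)}1$. It occurs in $\Ind_{P(\FF_q)}^{G(\FF_q)}1$ if and only if $E$ occurs in $\Ind_{W_M}^W1$. Let $a(E)$ be Lusztig's invariant, and let $b(E)$ be the least degree in which $E$ occurs in the symmetric algebra of the reflection representation.

\smallskip
\noindent(a) We have $a(E)\le b(E)$. Every constituent $E$ of $\Ind_{W_M}^W\sgn$ has $a(E)\ge|\Phi_M^+|=16$. In type $\lieg{E}_8$ the value $a=17$ does not occur. The representations with $a=16$ form one family, which is stable under $E\mapsto E^*$ and corresponds to the special orbit $\lieg{E}_8(a_7)$. See \cite[Chapter 4]{Lu1} and \cite[Chapter 13]{Car}.

\smallskip
\noindent(b) Let $\epsilon_E=\pm1$ be the scalar by which $w_0$ acts on $E$. The central element $T_{w_0}$ of the Hecke algebra acts on the $\pi_E$-isotypic component by $\epsilon_E\,q^{(120+a(E^*)-a(E))/2}$. See \cite[Chapter 5]{Lu1} or \cite[Chapter 9]{GP}.

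\smallskip
\noindent(c) Assume that $p$ is large. The special orbit attached to the family of $E^*$ has dimension $240-2a(E^*)$. The representation $\pi_E$ occurs in a generalized Gelfand--Graev representation of this orbit, and in none that belongs to an orbit of larger dimension \cite[Theorem 11.2]{Lu2}.

\smallskip
The generalized Gelfand--Graev representations of the even orbit $\lieg{E}_8(a_7)$ are the $\Ind_{N(\FF_q)}^{G(\FF_q)}\theta_f$ with $f$ generic.

\begin{prop}\label{prop:finite}
For generic $f\in V(\FF_q)$ we have
\[
\sum_{u\in N(\FF_q)}\varphi_f(wuw)=\epsilon_f\,q^{44}
\]
with $\epsilon_f=\pm1$. Both signs occur as $f$ varies.
\end{prop}

\begin{proof}
Since $\varphi_f$ is unique, it lies in an irreducible constituent $\pi_E$ of $\Ind_{P(\FF_q)}^{G(\FF_q)}1$. Then $a(E^*)\ge16$ by (a), and $240-2a(E^*)\ge208$ by (c). Hence $a(E^*)=a(E)=16$, and $T_{w_0}\varphi_f=\epsilon_Eq^{60}\varphi_f$ by (b). On the other hand $w$ normalizes $M$, so
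\[
T_{w_0}\varphi_f(g)=\sum_{u\in U(\FF_q)}\varphi_f(wug)=q^{16}\sum_{u\in N(\FF_q)}\varphi_f(wug).
\]
This proves the formula, with $\epsilon_f=\epsilon_E$.

The polynomials $\Pi=\prod_{\alpha\in\Phi_M^+}\alpha$ and $\omega\Pi$ have degrees $16$ and $17$, and they transform under $W_M$ by $\sgn$. Let $E^*$ be a constituent of the $W$-module generated by one of them. Then $16\le a(E^*)\le b(E^*)\le17$, so $a(E^*)=16$. By (c), $\pi_E$ contains $\theta_f$ for some generic $f$. It also occurs in $\Ind_{P(\FF_q)}^{G(\FF_q)}1$, so it contains $\varphi_f$. As $\sgn(w_0)=1$, we get $\epsilon_f=1$ from $\Pi$ and $\epsilon_f=-1$ from $\omega\Pi$.
\end{proof}

\section{The determination of the unramified integral}

In this section we prove Theorem \ref{th:local}, and we use its notation. Let $\varpi$ be a uniformizer. We write $I(s)=I(s,1)$ and
\[
X=q^{-s},\qquad Y=q^{-s-1/2},\qquad D(X)=\prod_{\St}\bigl(1-q^{-(m+1)/2}X^j\bigr).
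\]
The integral will be denoted by $J(X)$.

\subsection{The coefficients}
Choose a Chevalley lattice in the $i$-th fundamental representation and a primitive vector $v_i$ of the lowest weight $-\omega_i$. The lattice defines a $G(\OO)$-invariant norm. For $u\in U(k)$ put $\|u^{-1}v_i\|=q^{h_i(u)}$. The coordinate of $u^{-1}v_i$ along $v_i$ is $1$, so $h_i(u)\ge0$. We note the following.

\smallskip
\noindent$(*)$ Let $u$ lie in the unipotent radical of a standard parabolic subgroup $P'$. If $h_i(u)=0$ for every $\alpha_i$ that is not a root of the Levi factor of $P'$, then $u\in U(\OO)$.

\smallskip
\noindent Indeed, the hypothesis says that the point $u^{-1}\overline{P'}$ of $G/\overline{P'}$ reduces modulo $\varpi$ to a point of the open cell.

For $u\in N(k)$ we have $\varphi_s^0(wu)=q^{-h_5(u)(s+11/2)}$. The function $h_5$ is invariant under conjugation by $M(\OO)$. Let $\mathcal X_n$ be the finite set of $u\in N(k)/N(\OO)$ with $h_5(u)=n$. Then
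\begin{equation}\label{eq:series}
J=\sum_{n\ge0}q^{-5n}S_nY^n,\qquad S_n=\sum_{u\in\mathcal X_n}\psi(-f(u)),
\end{equation}
and $S_0=1$ by $(*)$. Put $t(c)=\operatorname{tr}\tau(c)$. The number of rational points of $Z(\bar f)$ is $1+t(c)$.

\begin{lm}\label{lm:first}
$S_1=t(c)\,q^5-(1+q+2q^2+2q^3+q^4)$.
\end{lm}

\begin{proof}
We first determine $\mathcal X_1$. Let $h_5(u)=1$. We use the Iwasawa decomposition for $\overline P$ and the Cartan decomposition of $M(k)$. After conjugating $u$ by $M(\OO)$ we have $u\in\overline N(k)\,\nu(\varpi)^{-1}G(\OO)$ with a cocharacter $\nu$ that is antidominant for $M$. Then $h_i(u)=(\nu,\omega_i)$ for all $i$. So $\nu=\alpha_5+\eta$, where $\eta$ is a sum of elements of $\Delta_M$. Since $(\nu,\eta)\le0$,
\[
2=(\nu-\eta,\nu-\eta)\geq(\nu,\nu)+(\eta,\eta).
\]
But $(\nu,\nu)\ge2$. Hence $\eta=0$, and $h_i(u)=0$ for $i\ne5$.

Write $u=x_{\alpha_5}(r)u'$, with $u'$ in the unipotent radical of the minimal parabolic subgroup attached to $\alpha_5$. Since $x_{\alpha_5}(r)$ fixes $v_i$ for $i\neq5$, $(*)$ shows that $u'$ is integral. Then $|r|=q$. We conclude that $\mathcal X_1$ is the $M(\OO)$-orbit of $x_{\alpha_5}(\varpi^{-1})N(\OO)$.

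Send $u\in\mathcal X_1$ to the reduction of $\varpi$ times its image in $\liea{g}_1$. This maps $\mathcal X_1$ onto the $M(\FF_q)$-orbit of the root vector $e_{\alpha_5}$, which is the set of nonzero tensors $v\otimes x\wedge y$. We claim that the map is bijective. The stabilizer in $M(\OO)$ of $e_{\alpha_5}$ modulo $\varpi$ is generated by the following elements: the $a\in T(\OO)$ with $\alpha_5(a)\equiv1$, the $x_\beta(\OO)$ with $\beta\in\Phi_M$ and $\alpha_5+\beta\notin\Phi$, and the $x_\beta(\varpi\OO)$ for the other $\beta\in\Phi_M$. The commutator of each of these with $x_{\alpha_5}(\varpi^{-1})$ lies in $N(\OO)$. This proves the claim.

Put $\psi_0(r)=\psi(\varpi^{-1}r)$. We have shown that
\[
S_1=\sum_{[v]\in\PP^3(\FF_q)}\ \sum_{x\wedge y\ne0}\psi_0(-A_v(x,y)).
\]
Each $x\wedge y\neq0$ comes from $q^3-q$ pairs $(x,y)$, and there are $q^6+q^5-q$ linearly dependent pairs. If $A_v$ has rank $r$, the inner sum is therefore
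\[
(q^{10-r}-q^6-q^5+q)/(q^3-q).
\]
This is $-(q^2+1)$ for $r=4$ and $q^5-(q^2+1)$ for $r=2$. Thus
\[
S_1=(1+t(c))q^5-(q^2+1)(1+q+q^2+q^3),
\]
which is the stated value.
\end{proof}

\begin{lm}\label{lm:cong}
For fixed $k$ and $\psi$, the sum $S_n$ is an integer $S_n(c)$ that depends only on the conjugacy class of $c$. Every class occurs. For every subgroup $H$ of $\Sym_5$ the average of $S_n(c)$ over $c\in H$ is an integer.
\end{lm}

\begin{proof}
Conjugation by $\omega(r)$, $r\in\ZZ_p^\times$, preserves $\mathcal X_n$ and multiplies $f$ by $r$. So the sum of roots of unity $S_n$ is Galois invariant, and it lies in $\ZZ$.

Let $k'$ be the maximal unramified extension of $k$, with integers $\OO'$ and Frobenius $\sigma$. Define $\mathcal X_n'\subset N(k')/N(\OO')$ in the same way as $\mathcal X_n$. The first Galois cohomology of $\OO'$ vanishes, so $\mathcal X_n$ is the set of fixed points of $\sigma$ in $\mathcal X_n'$. By the choice of $p_0$ we can write $f=mf_0$ with $m\in M(\OO')$. The element $m^{-1}\sigma(m)$ of $\Sym_5$ represents the class of $c$, and we take it for $c$. By Lang's theorem every class occurs. The map $u\mapsto m^{-1}um$ takes $\mathcal X_n$ onto the fixed points of $c\sigma$ in $\mathcal X_n'$. Hence
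\[
S_n=\sum_{u\in(\mathcal X'_n)^{c\sigma}}\psi(-f_0(u)).
\]

Now sum over $c\in H$. Only the $\sigma$-stable $H$-orbits in $\mathcal X_n'$ contribute. On such an orbit $f_0$ has a constant value, which lies in $k/\OO$. Each point $u$ of the orbit is fixed by $c\sigma$ for exactly $|H_u|$ elements $c$, where $H_u$ is its stabilizer. So the orbit contributes $|H|$ times a root of unity. The average is thus a rational algebraic integer.
\end{proof}

\subsection{The functional equation}
Let $\MM(s):I(s)\to I(-s)$ be given by $\MM(s)\varphi(g)=\int_{N(k)}\varphi(wug)\,du$. It is a rational function of $X$. In the Gindikin--Karpelevich formula the product over the roots telescopes along each string. The result is
\begin{equation}\label{eq:GK}
\MM(s)\varphi^0_s=\frac{D(X)}{A(X)}\,\varphi^0_{-s},\qquad A(X)=\prod_{\St}\bigl(1-q^{(m-1)/2}X^j\bigr).
\end{equation}

\begin{lm}\label{lm:nopole}
$\MM(s)$ has no pole with $\Re s<0$.
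\end{lm}

\begin{proof}
Suppose that $s$ is a pole with real part $x<0$. The leading Laurent coefficient is a nonzero intertwining operator $I(s)\to I(-s)$. Compose it with evaluation at $1$. We get a nonzero functional on the normalized Jacquet module of $I(s)$ for $B$, with exponent $-s\omega-\rho_M$. It vanishes on the functions supported in the open cell, because for these the integral at $g=1$ is entire.

By the geometric lemma \cite{BZ}, the other cells contribute the exponents $y(s\omega-\rho_M)$, where $y\in W$, $y\Phi_M^+\subset\Phi^+$ and $y\omega\ne-\omega$. One of them must equal $-s\omega-\rho_M$. Taking real parts and pairing with $\omega$, we find
\[
x(y\omega,\omega)-(y\rho_M,\omega)=20|x|.
\]
This is impossible, since $x(y\omega,\omega)<20|x|$ and $(y\rho_M,\omega)\ge0$.
\end{proof}

\begin{prop}\label{prop:fe}
$J(X)$ is a polynomial of degree $40$ with leading coefficient $\epsilon_{\bar f}\,q^{-60}$. The rational function $D(X)J(X^{-1})/J(X)$ has no pole in $1<|X|<\infty$.
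\end{prop}

\begin{proof}
Let $G_1$ be the kernel of $G(\OO)\to G(\FF_q)$ and put $a=\omega(\varpi)\in T(k)$. The character
\[
\psi'(u)=\psi(f(a^{-1}ua))=\psi(\varpi^{-1}f(u))
\]
of $N(k)$ agrees on $N(\OO)$ with the inflation of $\theta_{\bar f}$. Inflate $\theta_{\bar f}$ to the group $N(\OO)G_1$, and let $e$ be the corresponding idempotent. By section 2 the space $eI(s)$ is spanned by the standard section $\varphi_{f,s}$ that inflates $\varphi_{\bar f}$. The support of this section is $P(k)wN(\OO)$. So the functional
\[
J'(\varphi)=\int_{N(k)}\varphi(wu)\psi'(u)^{-1}du\qquad(\Re s>11/2)
\]
takes the value $1$ on it.

Let $v_s$ be the right translate of $\varphi^0_s$ by $a$. It is fixed by $\overline P(\OO)$. Since $G_1=(G_1\cap N)(G_1\cap\overline P)$, the vector $ev_s$ is obtained by averaging against $\psi'^{-1}$ over $N(\OO)$ alone. Therefore $J'(ev_s)=J'(v_s)$. We substitute $aua^{-1}$ for $u$ and use $wa=a^{-1}w$ and $|\omega(a)|=q^{-20}$. This gives $J'(v_s)=q^{-220}q^{20(s+11/2)}J(X)$. Hence
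\begin{equation}\label{eq:ev}
ev_s=q^{-110}X^{-20}J(X)\,\varphi_{f,s}.
\end{equation}
The value of the left side at $w$ is a Laurent polynomial in $X$. So the power series $J$ is a polynomial, and \eqref{eq:ev} holds for all $s$.

The operator $\MM(s)$ commutes with $e$, so $\MM(s)\varphi_{f,s}=\gamma(X)\varphi_{f,-s}$ for a rational function $\gamma$. Applying $\MM(s)$ to \eqref{eq:ev} and using \eqref{eq:GK}, we obtain
\begin{equation}\label{eq:gamma}
\gamma(X)=\frac{D(X)}{A(X)}\cdot\frac{X^{40}J(X^{-1})}{J(X)}.
\end{equation}
The last assertion of the proposition now follows from Lemma \ref{lm:nopole}.

Finally, $\gamma(X)=\int_{N(k)}\varphi_{f,s}(wuw)\,du$ for large real $s$, and the integrand is bounded by $q^{-h_5(u)(s+11/2)}$. As $s\to+\infty$, only the integral over $N(\OO)$ survives, by $(*)$. Proposition \ref{prop:finite} gives $\gamma(0)=q^{-104}\epsilon_{\bar f}\,q^{44}$. Since $D(0)=A(0)=J(0)=1$, \eqref{eq:gamma} gives the degree and the leading coefficient.
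\end{proof}

\begin{prop}\label{prop:div}
$J=D/Q$, where $Q\in\ZZ[Y]$ has degree $4$, constant term $1$ and leading coefficient $\epsilon_{\bar f}$, and $Q$ divides $(1-Y^2)(1-Y^3)(1-Y^4)(1-Y^5)$.
\end{prop}

\begin{proof}
Write $J(X)=\prod_{i=1}^{40}(1-\beta_iX)$, and let $n(\beta)$ be the multiplicity of $\beta$ among the $\beta_i$. Let $\mathcal B$ be the multiset in which each $\beta$ with $0<|\beta|<1$ has multiplicity $\max\{0,n(\beta)-n(\beta^{-1})\}$. The remaining $\beta_i$ either come in pairs $\beta,\beta^{-1}$ or have absolute value at least $1$. By Proposition \ref{prop:fe}, $\mathcal B$ is contained in the multiset of inverse roots of $D$.

By \eqref{eq:num}, $D$ has $44$ inverse roots. Each has absolute value at most $q^{-1/2}$, and the product of these absolute values is $q^{-62}$. Since $|\mathcal B|\le40$, we have
\[
q^{-60}=\prod_{i=1}^{40}|\beta_i|\ \ge\ \prod_{\beta\in\mathcal B}|\beta|\ \ge\ q^{-62}\,q^{(44-|\mathcal B|)/2}\ \ge\ q^{-60}.
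\]
So equality holds throughout. It follows that $|\mathcal B|=40$, that $J$ divides $D$, and that the four remaining inverse roots of $D$ have absolute value $q^{-1/2}$. Such roots come only from the four strings with $m=j-1$, whose factors in $D$ are the $1-Y^j$ for $2\le j\le5$.

As polynomials in $Y$, both $D$ and $J$ have rational coefficients. Hence $Q=D/J$ is a product of cyclotomic polynomials, up to sign. The leading coefficients of $D$ and $J$ in $X$ are $q^{-62}$ and $\epsilon_{\bar f}\,q^{-60}$, and this gives that of $Q$.
\end{proof}

\subsection{The proof of Theorem \ref{th:local}}
By Lemma \ref{lm:cong}, $Q=Q_c$ depends only on the class of $c$. We must show that $Q_c=\det(1-Y\tau(c))$.

The coefficient of $Y$ in $D$ is $-(q^{-5}+q^{-4}+2q^{-3}+2q^{-2}+q^{-1})$. Comparing with \eqref{eq:series} and Lemma \ref{lm:first}, we see that
\[
Q_c=1-t(c)Y+e(c)Y^2+\cdots
\]
for some integer $e(c)$. The corresponding coefficient of $\det(1-Y\tau(c))$ is $\operatorname{tr}\wedge^2\tau(c)$. Put $\delta(c)=e(c)-\operatorname{tr}\wedge^2\tau(c)$. The following table lists, for each class, all polynomials that are allowed by Proposition \ref{prop:div} and have the correct linear term.
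\[
\begin{array}{lrllr}
c & t(c) & \det(1-Y\tau(c)) & \text{other candidates} & \delta\\[3pt]
1 & 4 & (1-Y)^4 & \text{none} &\\
(123) & 1 & (1-Y)(1-Y^3) & \text{none} &\\
(12)(34) & 0 & (1-Y^2)^2 & 1-Y^4 & 2\\
(12345) & -1 & 1+Y+Y^2+Y^3+Y^4 & (1\pm Y^2)(1+Y+Y^2) & \pm1\\
(12) & 2 & (1-Y)^2(1-Y^2) & (1-Y)^2(1+Y^2) & 2\\
(1234) & 0 & 1-Y^4 & (1-Y^2)^2 & -2\\
(123)(45) & -1 & (1-Y^2)(1+Y+Y^2) & 1+Y+Y^2+Y^3+Y^4 & 1\\
 & & & (1+Y^2)(1+Y+Y^2) & 2
\end{array}
\]
It is therefore enough to prove that $\delta=0$.

Let $D_1,D_2\in\ZZ[1/p]$ be the coefficients of $Y$ and $Y^2$ in $D$. Then
\[
q^{-10}S_2(c)=t(c)^2-e(c)+D_1t(c)+D_2.
\]
The average of a character over a subgroup is an integer. By Lemma \ref{lm:cong}, the average of $\delta$ over any subgroup of $\Sym_5$ thus lies in $\ZZ[1/p]$. Since $p>5$, it lies in $\ZZ$.

For the cyclic group of order five this says that $4\delta((12345))/5\in\ZZ$, so $\delta((12345))=0$. For the four-group of double transpositions it says that $3\delta((12)(34))/4\in\ZZ$, so $\delta((12)(34))=0$. For $\Sym_5$ itself it says that
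\[
10\,\delta((12))+30\,\delta((1234))+20\,\delta((123)(45))
\]
is divisible by $120$. By the table, these three values of $\delta$ are either $0,0,0$ or $2,-2,2$.

In the second case all seven polynomials $Q_c$ would have leading coefficient $1$. Then $\epsilon_{\bar f}=1$ for every generic $\bar f$, contrary to Proposition \ref{prop:finite}. Hence $\delta=0$, and Theorem \ref{th:local} is proved. \qed

\section{Normalized intertwining operators}

In this section $k$ is any local field of characteristic zero. For a quasi-character $\eta$ of $k^\times$ we define $\Re\eta$ by $|\eta|=\ab^{\Re\eta}$. Let $\mathcal Z$ be the group of the quasi-characters $\ab^n$ if $k$ is non-archimedean, $\sgn^{n'}\ab^n$ if $k=\RR$, and $z\mapsto z^n\bar z^{n'}$ if $k=\CC$, where $n,n'\in\ZZ$.

For a quasi-character $\lambda$ of $T(k)$ put $\lambda_\alpha=\lambda\circ\alpha^\vee$. We call the root $\alpha$ \emph{critical} for $\lambda$ if $\lambda_\alpha\in\mathcal Z$ and $|\Re\lambda_\alpha|\ge1$. If $\Psi\subset\Phi$ is a positive system, let $I_\Psi(\lambda)$ be the representation obtained from $\lambda$ by normalized induction from the corresponding Borel subgroup. Let
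\[
\NN_{\Psi'|\Psi}(\lambda):I_\Psi(\lambda)\to I_{\Psi'}(\lambda)
\]
be the standard intertwining operator with Langlands' normalization. We recall the following facts (cf.\ \cite{Ar} for the first three).

\smallskip
\noindent(N1) $\NN_{\Psi''|\Psi}=\NN_{\Psi''|\Psi'}\NN_{\Psi'|\Psi}$ up to a nonzero constant. The operators are compatible with induction in stages.

\smallskip
\noindent(N2) $\NN_{\Psi'|\Psi}$ is holomorphic at $\lambda$ unless $\Psi\setminus\Psi'$ contains a critical root with $\Re\lambda_\alpha<0$. Hence it is holomorphic and bijective if $\Psi$ and $\Psi'$ contain the same critical roots.

\smallskip
\noindent(N3) If $\Re\lambda_\alpha\ge0$ for all $\alpha\in\Psi$, then $\NN_{-\Psi|\Psi}(\lambda)\ne0$. By (N1) and (N2), every $\NN_{\Psi'|\Psi}(\lambda)$ is then nonzero. If $\lambda_\alpha=\ab$ for all simple roots of $\Psi$, then the image of $\NN_{-\Psi|\Psi}(\lambda)$ is one dimensional. The same holds for Levi subgroups.

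\smallskip
\noindent(N4) The representation of $\lieg{GL}_{a+b}(k)$ obtained by normalized induction from the character $\eta_1(\det)\otimes\eta_2(\det)$ of $\lieg{GL}_a\times\lieg{GL}_b$ is irreducible if $|\Re(\eta_1/\eta_2)|<1+|a-b|/2$. See \cite[I.9]{MW1} or \cite{Go}.

\smallskip
We may apply (N4) to a Levi subgroup $L$ of $G$ of type $\lieg{A}_{a+b-1}$. Indeed, the center of $L$ is a split torus. So the $k$-points of the fiber product of $L$ and $\lieg{GL}_{a+b}$ over $\lieg{PGL}_{a+b}$ map onto those of both factors, and on this group the two induced representations differ by a character.

Let $\chi$ be a unitary character of $k^\times$. Put
\[
\lambda(s)=(\chi\circ\omega)\,\ab^{s\omega+\rho_M},\qquad\Psi_P=\Phi_N\cup(-\Phi_M^+).
\]
If $\alpha\in\Phi_j$ has level $h$, then $\lambda(s)_\alpha=\chi^j\ab^{js+h}$. We have $I(s,\chi)\subset I_{\Psi_P}(\lambda(s))$. By (N3) for $M$, this subspace is the image of $\NN_{\Psi_P|\Phi^+}(\lambda(s))$.

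Fix $s_0$ with real part $x$, where $0<x<1/2$. Let $\Psi_d$ be a positive system for which $x\omega+\rho_M$ is dominant. All the operators $\NN_{\Psi|\Psi_d}$ are holomorphic at $\lambda(s_0)$. For $s$ near $s_0$, the operator $\NN_{\Psi_P|\Psi_d}(\lambda(s))$ takes its values in $I(s,\chi)$, by (N1).

\begin{prop}\label{prop:onto}
The image of $\NN_{\Psi_P|\Psi_d}(\lambda(s_0))$ is all of $I(s_0,\chi)$.
\end{prop}

\begin{proof}
All operators are evaluated at $\lambda=\lambda(s_0)$. Put $\mu=\chi\ab^{s_0+1/2}$. For $\alpha\in\Phi_j$ we have $\lambda_\alpha\in\mu^j\mathcal Z$. An element of $\mathcal Z$ that is the square of a quasi-character has integral real part, while $1<\Re\mu^2<2$. So $\mu^2\notin\mathcal Z$. It follows that $\mu^j\in\mathcal Z$ for at most one $j$ with $1\le j\le5$, and that this $j$ is $3$, $4$ or $5$. If there is no such $j$, then $\NN_{\Phi^+|\Psi_d}$ is bijective and we are done.

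Otherwise all critical roots lie in the root system $\Sigma=\Phi_M\cup\Phi_j\cup\Phi_{-j}$. The simple roots of $\Sigma^+=\Sigma\cap\Phi^+$ are the elements of $\Delta_M$ and the lowest root $\beta$ of $\Phi_j$. We choose a connected subdiagram $\Delta'$ that contains $\beta$, and let $\Phi'$ be the subsystem that it generates.
\[
\begin{array}{ccccl}
j & \Sigma & \Delta' & \Delta'\setminus\{\beta\} & \text{levels in }\Phi'\cap\Phi_j\\[3pt]
3 & \lieg{A}_8 & \lieg{A}_7 & \lieg{A}_3\times\lieg{A}_3 & \{1,0,-1,-2\}+\{\pm\frac12,\pm\frac32\}\\[2pt]
4 & \lieg{D}_5\times\lieg{A}_3 & \lieg{A}_3 & \lieg{A}_2 & -1,-2,-3\\[2pt]
5 & \lieg{A}_4\times\lieg{A}_4 & \lieg{A}_4 & \lieg{A}_3 & \pm\frac12,\pm\frac32
\end{array}
\]
For $j=3$ we have removed the end node that belongs to the factor $\lieg{A}_4$ of $M$. For $j=4$ we have taken the subdiagram $\lieg{D}_3$ of $\lieg{D}_5$, and for $j=5$ the component of $\beta$. We need three properties of $\Phi'$.

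(i) A critical root $\alpha\in\Sigma^+\setminus\Phi'$ has $\Re\lambda_\alpha>0$. This is clear for $\alpha\in\Phi_M^+$. The roots in $\Phi_j\setminus\Phi'$ have level at least $-1$, so for them $\Re\lambda_\alpha>-1$, and a critical one has $\Re\lambda_\alpha\geq1$.

(ii) $\Phi'=\Phi\cap\QQ\Delta'$, so $\Phi'$ is the root system of a Levi subgroup $L$. Indeed, the only proper inclusion of $\lieg{A}_3$, $\lieg{A}_4$ or $\lieg{A}_7$ in a simply laced system of the same rank is $\lieg{A}_7\subset\lieg{E}_7$, where the index of the root lattices is $2$. This cannot occur here, because $\ZZ\Delta'$ is a direct summand of $\ZZ\Sigma$, and $\ZZ\Sigma$ has index $3$ in $\ZZ\Phi$.

(iii) The mean of $\Re\lambda_\alpha$ over $\alpha\in\Phi'\cap\Phi_j$ is $3x-\frac12$, $4x-2$ or $5x$ in the three cases. Its absolute value is less than $1$, $2$ or $\frac52$ respectively. These are the bounds in (N4) for $(a,b)=(4,4),(3,1),(4,1)$.

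Choose a generic vector $\xi$ that is orthogonal to $\Delta'$ and positive on the other simple roots of $\Sigma^+$. Put $R=\{\alpha\in\Phi\mid(\alpha,\xi)>0\}$. By (ii),
\[
\Psi_0=R\cup(\Phi^+\cap\Phi'),\qquad\Psi_1=R\cup(\Psi_d\cap\Phi'),\qquad\Psi_2=R\cup(\Psi_P\cap\Phi')
\]
are positive systems, and the operators between them are induced from $L$. On $L$, the image of $\NN_{\Psi_2|\Psi_0}$ is induced from a character of a maximal parabolic subgroup. It is irreducible by (iii) and (N4). Also on $L$, the operator $\NN_{\Psi_2|\Psi_1}$ is nonzero by (N3), and it factors through $\NN_{\Psi_2|\Psi_0}$. So these two operators have the same image, first on $L$ and then on $G$.

We have $\Psi_0\cap\Sigma=\Sigma^+$, so $\Psi_0$ and $\Phi^+$ contain the same critical roots. By (i) the same is true of $\Psi_1$ and $\Psi_d$. The critical roots in $\Psi_2\setminus\Psi_P$ lie in $\Phi_M^+$. Therefore in the factorizations
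\begin{align*}
\NN_{\Psi_P|\Psi_d}&=\NN_{\Psi_P|\Psi_2}\,\NN_{\Psi_2|\Psi_1}\,\NN_{\Psi_1|\Psi_d},\\
\NN_{\Psi_P|\Phi^+}&=\NN_{\Psi_P|\Psi_2}\,\NN_{\Psi_2|\Psi_0}\,\NN_{\Psi_0|\Phi^+},
\end{align*}
which hold up to constants, all factors are holomorphic and the last factors are bijective. Hence the left sides have the same image.
\end{proof}

\section{The proofs of the global theorems}

\subsection{The Eisenstein series}
In this subsection we prove Theorem \ref{th:eis}. A unitary character of $M(\Ade)$ that is trivial on $M(F)$ is square integrable modulo the center. Eisenstein series induced from such forms are holomorphic on the line $\Re s=0$ (\cite{La}, \cite[VI.2.1]{MW2}). So we fix $s_0$ with real part $x$, where $0<x<1/2$. We use the adelic version of the notation of section 4, and put $\lambda^0=\lambda(s_0)$.

For a Hecke quasi-character $\eta$ put $L(\eta)=\Lambda(0,\eta)$ and $\eta^*=\eta^{-1}\ab$. The function $L$ has simple poles at $\eta=1$ and $\eta=\ab$ and no others. Its zeros lie in $0<\Re\eta<1$. It satisfies $L(\eta)=\varepsilon(\eta)L(\eta^*)$, where $\varepsilon$ is entire and $\varepsilon(\eta)\varepsilon(\eta^*)=1$. Quadratic characters have root number one, so $\varepsilon(\eta)=1$ if $\eta=\eta^*$. The global intertwining operators are
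\[
\MM_{\Psi'|\Psi}(\lambda)=\prod_{\alpha\in\Psi\setminus\Psi'}r(\lambda_\alpha)\cdot\NN_{\Psi'|\Psi}(\lambda),\qquad r(\eta)=\frac{L(\eta^{-1}\ab)}{L(\eta\ab)}=\frac{L(\eta)}{\varepsilon(\eta)L(\eta\ab)}.
\]
Up to a constant, $\NN_{\Psi'|\Psi}$ is the tensor product of the local normalized operators. The global operators satisfy (N1) with constant $1$.

\smallskip
\emph{Step 1. Reduction to a constant term.} Apply Proposition \ref{prop:onto} at every place. On each isotypic space of the maximal compact subgroup, $\NN_{\Psi_P|\Psi_d}(\lambda(s))$ then has a holomorphic right inverse on $I(s,\chi)$ near $s_0$. So it is enough to consider the sections $\varphi_s=\NN_{\Psi_P|\Psi_d}(\lambda(s))\phi$, where $\phi$ is a standard section of $I_{\Psi_d}(\lambda)$.

The series $E(\cdot,\varphi_s)$ has cuspidal support on $B$. The same is then true of its leading Laurent coefficient at $s_0$, which must therefore have a nonzero constant term along $B$ (cf.\ \cite[I.3.4, IV.1.9]{MW2}). It suffices to show that the constant term $C(s)$ of $E(\cdot,\varphi_s)$, evaluated at a fixed $g\in G(\Ade)$, is holomorphic at $s_0$.

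For a positive system $\Psi$ let $y_\Psi\in G(F)$ represent the element of $W$ that takes $\Phi^+$ to $\Psi$. Put
\[
F_\Psi(\lambda)=\bigl(\NN_{\Psi|\Psi_d}(\lambda)\phi\bigr)(y_\Psi g),\qquad\lambda=\lambda^0\ab^\nu,\quad\nu\in\CC^8.
\]
These functions are holomorphic near $\nu=0$. The Bruhat decomposition and (N1) give
\begin{equation}\label{eq:const}
C(s)=\sum_{\Psi\supset-\Phi_M^+}c_\Psi(s)F_\Psi(\lambda(s)),\qquad c_\Psi(s)=\prod_{\alpha\in\Phi_N\setminus\Psi}r(\lambda(s)_\alpha).
\end{equation}

\smallskip
\emph{Step 2. The coefficients.} Let $\Psi\supset-\Phi_M^+$, and let $n_{j,h}$ be the number of roots of level $h$ in $\Phi_j\setminus\Psi$. The span of the root spaces for $\Phi_j\setminus\Psi$ is stable under the root vectors for $\Phi_M^+$. A principal nilpotent element $\sum_{\alpha\in\Delta_M}e_\alpha$ raises the level by one, and it is injective on the spaces of negative level. Hence $n_{j,h}\ge n_{j,h-1}$ for $h<1$. Up to $\varepsilon$-factors,
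\begin{equation}\label{eq:tele}
c_\Psi(s)=\prod_{j,h}L\bigl(\chi^j\ab^{js+h}\bigr)^{n_{j,h}-n_{j,h-1}}.
\end{equation}
Negative exponents occur only for $h\geq1$, where the real part is greater than $1$. Thus the zeros of $L$ cause no poles in $c_\Psi$. The poles of $L$ may do so, and we must show that these cancel in \eqref{eq:const}.

\smallskip
\emph{Step 3. A symmetry.} Suppose that $\lambda^0_\alpha=1$. We claim that
\begin{equation}\label{eq:sym}
F_{s_\alpha\Psi}(\lambda)=F_\Psi(\lambda)\quad\text{on the hyperplane }(\nu,\alpha)=0.
\end{equation}
At a generic point of this hyperplane the global intertwining operator attached to the reflection $s_\alpha$ is $-1$. For a simple root this is the classical statement for $\lieg{SL}_2$ (cf.\ \cite[Proposition 6.3]{KS}). The general case follows by conjugating $s_\alpha$ to a simple reflection. Hence $(\MM_{\Psi|\Psi_d}(\lambda)\phi)(y_\Psi g)$ changes sign there when $\Psi$ is replaced by $s_\alpha\Psi$.

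This quantity equals $F_\Psi\Pi_\Psi/\Pi_{\Psi_d}$, where
\[
\Pi_\Psi(\lambda)=\prod_{\beta\in\Psi}L(\lambda_\beta\ab).
\]
Each $\Pi_\Psi$ has a simple pole along the hyperplane, and $\Pi_{s_\alpha\Psi}(\lambda)=\Pi_\Psi(s_\alpha\lambda)$. So $\Pi_\Psi$ and $\Pi_{s_\alpha\Psi}$ have opposite residues. This proves \eqref{eq:sym}.

\smallskip
\emph{Step 4. The cancellation.} Let $\mathcal E$ be the finite set of the characters $\lambda^0_\alpha$ and $\lambda^0_\alpha\ab$, $\alpha\in\Phi$. In this step we assume that $L$ has no zero in $\mathcal E$. Consider
\[
H(\lambda)=\prod_{\alpha:\ \lambda^0_\alpha=\ab}(\nu,\alpha)\cdot\sum_{\Psi}F_\Psi(\lambda)\Pi_\Psi(\lambda),
\]
where the sum is over all positive systems. Near $\nu=0$ the poles of the $\Pi_\Psi$ are simple, and they lie on the hyperplanes $(\nu,\alpha)=0$ with $\lambda^0_\alpha=\ab$ or $\lambda^0_\alpha=1$. The first kind is removed by the product in front. The second kind cancels between $\Psi$ and $s_\alpha\Psi$, by Step 3. So $H$ is holomorphic near $\nu=0$.

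We restrict $H$ to the line $\nu=(s-s_0)\omega$. Every $\alpha\in\Delta_M$ occurs in the product in front and vanishes on this line. So the term of $\Psi$ survives only if $\Psi\supset-\Delta_M$, and then the factors that belong to $\Phi_M$ give a nonzero constant independent of $\Psi$. Let $N_i$ be the number of $\alpha\in\Phi_N$ with $\lambda^0_\alpha=\ab^i$. Up to a nonzero constant we obtain
\[
H(\lambda(s))=(s-s_0)^{N_1+N_{-1}}\prod_{\alpha\in\Phi_N}L(\lambda(s)_\alpha\ab)\cdot C(s).
\]
By our assumption, the product over $\Phi_N$ has a pole of order exactly $N_0+N_{-1}$ at $s_0$. Hence $(s-s_0)^{N_1-N_0}C(s)$ is holomorphic.

It remains to see that $N_1\le N_0$. Suppose that a string $(j,m)$ contributes to $N_1$. It does so at the level $1-jx$. Then $jx\in j/2+\ZZ$ and $jx<j/2$, so $jx\le j/2-1\le(m-1)/2$ by \eqref{eq:num}. Thus the string also contains the level $-jx$, and it contributes to $N_0$. We conclude that $C$ is holomorphic at $s_0$.

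\smallskip
\emph{Step 5. Removal of the assumption.} The set $\mathcal E$ is stable under $\eta\mapsto\eta^*$. We define a holomorphic function $u$ near $\mathcal E$ as follows. Near a point that is not a zero of $L$, put $u=0$. Near a zero with $\eta=\eta^*$, put $u=1+\varepsilon$. For a pair of zeros $\eta\ne\eta^*$, put $u=1$ near one and $u=\varepsilon$ near the other. Then $u(\eta)=\varepsilon(\eta)u(\eta^*)$, and $u$ is nonzero at the zeros of $L$ in $\mathcal E$. So $L_\kappa=L+\kappa u$ has the same poles and the same functional equation as $L$. For $\kappa\ne0$ it has no zero in $\mathcal E$.

Define $C_\kappa(s)$ by \eqref{eq:const}, with the same functions $F_\Psi$ but with $L_\kappa$ in place of $L$. Formula \eqref{eq:tele} holds for $L_\kappa$, and its denominators do not depend on $\kappa$. Hence $C_\kappa(s)$ is holomorphic in $(s,\kappa)$ for $s$ in a fixed punctured disc about $s_0$. Step 4 used only \eqref{eq:sym} and the position of the poles and zeros of $L$, so it applies to $L_\kappa$ for $\kappa\ne0$. Thus the coefficients of the negative powers of $s-s_0$ in $C_\kappa$ vanish for $\kappa\ne0$. They are continuous in $\kappa$, so they vanish for $\kappa=0$ as well. This proves Theorem \ref{th:eis}. \qed

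\subsection{The Fourier coefficient}
We now prove Theorem \ref{th:main}. By Theorem \ref{th:WY} there is a generic $f\in V(F)$ such that $Z(f)$ is isomorphic to the Galois set of the $F$-embeddings of $K$. Let $\psi$ be a nontrivial character of $\Ade/F$. For a factorizable standard section put
\[
E_f(s)=\int_{N(F)\backslash N(\Ade)}E(u,\varphi_s)\,\psi(-f(u))\,du.
\]
By Theorem \ref{th:eis}, $E_f$ is holomorphic for $0\le\Re s<1/2$. For $\Re s>11/2$ we unfold the integral into a sum over $P(F)\backslash G(F)/N(F)$. By Lemma \ref{lm:cell} only the open double coset contributes, so
\[
E_f(s)=\prod_vJ_v(s),\qquad J_v(s)=\int_{N(F_v)}\varphi_{v,s}(wu)\,\psi_v(-f(u))\,du.
\]

Let $S$ be a finite set of places outside which $\chi_v$ is unramified and the hypotheses of Theorem \ref{th:local} hold. For $v\notin S$ we take the spherical section. An unramified character only shifts $s$, so Theorem \ref{th:local} gives
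\begin{equation}\label{eq:main}
L^S\bigl(s+\tfrac12,\tau_K\otimes\chi\bigr)\prod_{v\in S}J_v(s)=E_f(s)\prod_{(j,m)\in\St}L^S\bigl(js+\tfrac{m+1}{2},\chi^j\bigr).
\end{equation}

Given $s_0$, we can choose the sections at $v\in S$ so that $J_v$ is entire and $J_v(s_0)\ne0$. At a finite place we take a standard section with small support around $w$. Then $J_v$ is an integral over a small compact set, and it has both properties. At an archimedean place we use Wallach's theorem \cite{Wa}, which applies because $\liea{p}$ is given by an even $\liea{sl}_2$-triple. It says that $J_v(s)$ is entire for every smooth standard section, and that for each $s$ it is a continuous functional on the space of these sections. At $s_0$ this functional is nonzero on a smooth section with small support around $w$. By density it is nonzero on a section that is finite under the maximal compact subgroup.

On the right side of \eqref{eq:main}, every $L$-function converges absolutely for $\Re s\ge0$, except for the single factor $L^S(2s+1,\chi^2)$. The local factors of $\tau_K\otimes\chi$ at $v\in S$ are finite and nonzero for $\Re z>0$. Hence $\Lambda(z,\tau_K\otimes\chi)$ is holomorphic for $1/2\le\Re z<1$, except for at most a simple pole at a point where $\chi\ab^{z-1/2}$ has trivial square.

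To exclude that pole, we may twist $\chi$ and assume that $\chi^2=1$ and $z=1/2$. Both $\chi$ and $\chi\circ N_{K/F}$ are then self-dual with root number one. So both $L$-functions have even order at $1/2$, and their quotient cannot have a simple pole.

We apply this to $\chi$ and to $\chi^{-1}$. The functional equation then shows that $\Lambda(z,\tau_K\otimes\chi)$ is holomorphic for $0<\Re z<1$.

For $\Re z\ge1$ the function $\Lambda(z,\chi)$ has no zeros. So the quotient has a pole there only if $\chi\ab^{z-1}$ is nontrivial and becomes trivial on composition with $N_{K/F}$. By class field theory $K/F$ is then cyclic, and $\chi\ab^{z-1}$ is a character of its Galois group. The half plane $\Re z\le0$ is again handled by the functional equation. The archimedean factors of $\tau_K$ have no zeros, so $\zeta_K/\zeta_F$ is entire as well. This proves Theorem \ref{th:main}.

Finally, the irreducible four dimensional representations of $\Sym_5$ are $\tau$ and $\tau\otimes\sgn$, and the only one of $\mathfrak{A}_5$ is the restriction of $\tau$. Thus the representation $\sigma$ of Corollary \ref{cor:artin} is a twist of $\tau_K$ for a quintic extension that is not cyclic, and the corollary follows. \qed

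\end{document}
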